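\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\XX}{\mathbb X}
\newcommand{\oo}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathcal R}
\newcommand{\UU}{\mathcal U}
\newcommand{\T}{\mathsf T}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\xx}{\mathfrak X}
\newcommand{\tG}{\widetilde{\mathfrak G}}
\newcommand{\tX}{\widetilde X}
\newcommand{\norm}{{\operatorname{norm}}}

\begin{document}
\title{The isospectral commuting variety over the integers\\ and in small characteristic}
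\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ginzburg proved that the normalized isospectral commuting variety of a complex reductive Lie algebra is Gorenstein. We establish the Gorenstein property over $\Z$ for the isospectral commuting variety of every split reductive group. Over an algebraically closed field of arbitrary characteristic we determine exactly when it holds: it fails only in characteristic $2$, for groups with a symplectic direct factor. For Lie algebras we extend Ginzburg's theorem to all odd good characteristics, with the single exception of a factor $\mathfrak{sl}_3$ in characteristic $3$, where it is false. The role of Hodge theory is taken over by a filtration of the diagonal of the multiplicative Grothendieck--Springer resolution.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation}
Let $k$ be an algebraically closed field of characteristic $p\ge0$. Unless stated otherwise, $G$ is a connected reductive group over $k$, with Borel subgroup $B=TU$ and Weyl group $W$. The Lie algebras of $G,B,T,U$ are $\g,\fb,\ft,\fn$. Put $r=\dim T$, $N=\dim U$ and $d=\dim G+r$.

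The roots of $B$ are taken to be negative. Let $\XX$ be the character lattice of $T$, with its dominance order, and let $\eta^+$ be the dominant weight in $W\eta$. We write $\oo(\eta)$ for the line bundle on $G/B$ attached to $\eta$, and for its pull-backs. A root $\alpha$ \emph{kills} $t\in T$, resp.\ $t\in\ft$, if $\alpha(t)=1$, resp.\ $d\alpha(t)=0$. The term ``Gorenstein'' includes ``Cohen--Macaulay''.

\subsection{Definition of the isospectral varieties}
The \emph{isospectral commuting variety} $X=X(G)$ is the reduced closure of the image of
\[
G\times T^2\to G^2\times T^2,\qquad (h,t_1,t_2)\mapsto(ht_1h^{-1},\,ht_2h^{-1},\,t_1,\,t_2).
\]
This definition also makes sense for a split reductive group over $\Z$. The adjoint action defines in the same way a variety $\xx=\xx(\g)\subset\g^2\times\ft^2$. We denote the normalizations by $X_\norm$ and $\xx_\norm$.

For $k=\mathbb C$, the variety $\xx$ is the one studied by Ginzburg, see \cite[Lemma 2.1.3]{Gi}. He proved Haiman's conjecture \cite{Ha} that $\xx_\norm$ is Gorenstein, and showed that its canonical sheaf is trivial \cite[Theorem 1.3.4]{Gi}. The proof rests on Saito's theory of Hodge modules.

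\subsection{Main results}
For groups, the Gorenstein property holds integrally, with no prime inverted.

\begin{thm}[\S\ref{overZ}]\label{mainZ}
Let $G$ be a split reductive group over $\Z$. Then $X_\norm$ is flat over $\Z$, its geometric fibers are integral and Gorenstein, and its relative dualizing sheaf is trivial.
\end{thm}

Normalization need not commute with reduction modulo $p$, so the question over a field is a different one. It has the following complete answer.

\begin{thm}[\S\S\ref{complete}, \ref{sp}]\label{mainG}
Let $G$ be any connected reductive group over $k$.

{\rm(i)} If $p=2$ and $G$ has a direct factor $Sp_{2n}$, $n\ge1$, then $X_\norm$ is not Gorenstein.

{\rm(ii)} In all other cases $X_\norm$ is Gorenstein with trivial canonical sheaf, and it is obtained by base change from the scheme in Theorem \ref{mainZ}.
\end{thm}

Case (i) occurs exactly when $d\alpha=0$ for some root $\alpha$. Indeed, $\alpha\in p\XX$ forces $p=2$ and $\alpha$ to be a long root in a component of type $C_n$. The elements $w\alpha/2\in\XX$ then span the weight lattice of that component, so it splits off.

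For Lie algebras a different exception appears.

\begin{thm}[\S\S\ref{complete}, \ref{sl3}]\label{mainL}
Let $p\ne2$.

{\rm(i)} If $p=3$ and $G$ has a direct factor $SL_3$ or $G_2$, then $\xx_\norm$ is not Gorenstein.

{\rm(ii)} If $p$ is zero or good for $G$, and we are not in case {\rm(i)}, then $\xx_\norm$ is Gorenstein with trivial canonical sheaf.
\end{thm}

Ginzburg's theorem is the case $p=0$. The theorem makes no assumption on the isogeny type or on the existence of an invariant form. We do not settle the Lie algebra problem for $p=2$, for types $F_4,E_6,E_7,E_8$ with $p=3$, or for $E_8$ with $p=5$. Theorem \ref{mainG} covers the corresponding groups.

\subsection{A vanishing theorem}\label{defA}
Put $\tG=G\times_B(B\times B)$. There is a projective morphism $\pi:\tG\to G^2\times T^2$, and the commutator gives a morphism $\kappa:\tG\to G\times_BU$. View $G/B$ as the unit section of $G\times_BU$ and set
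\[
\tX=\kappa^{-1}(G/B),\qquad \A=L\kappa^*\oo_{G/B}.
\]
In the \emph{Lie algebra case} we use the same symbols for the objects built from $\fb\times\fb\to\fn$. Then $\A$ is the DG algebra of \cite[\S3.4]{Gi}.

\begin{thm}[\S\ref{vansec}]\label{van}
For every dominant $\mu$ and $i>0$, one has $\mathbb H^i(\tG,\A\otimes\oo(\mu))=0$. This holds in the group case for all $p$, and in the Lie algebra case if $p$ is zero or good.
\end{thm}

\subsection{Relation to earlier work}
The complex $\A$ is due to Ginzburg in the Lie algebra case. So is the plan of combining its vanishing and self-duality with an estimate in codimension two \cite[\S\S2.6, 4.5]{Gi}. Sempliner and Yang \cite{SY} proved that the commuting schemes of $G$ and $\g$ are normal and Cohen--Macaulay when $p=0$ or $p$ exceeds the Coxeter number, with one more prime excluded in each of the types $E_7,E_8$. They use the categorical local Langlands correspondence. Our results concern the isospectral cover and do not depend on theirs.

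The tools of \S\ref{GS} are multiplicative versions of known ones. The objects $\Delta_\eta,\nabla_\eta$ are Bezrukavnikov's exotic standard and costandard objects \cite{Be}. The braid group action was constructed for Lie algebras by Bezrukavnikov and Riche \cite{BR}, and the use of positive braids comes from Bezrukavnikov and Mirkovi\'c \cite{BM}. Mautner and Riche \cite{MR} described the exotic objects by braids, and proved an Ext-vanishing like Proposition \ref{pos} under Jantzen's standard hypotheses. We need these statements for groups in every characteristic, so we prove them.

The interpretation of complexes such as $R\pi_*\A$ as traces is due to Ben-Zvi, Chen, Helm and Nadler \cite{BCHN}. Propp \cite{Pro} used it, together with the noncommutative Springer resolution, to bound the cohomology of coherent Springer sheaves in characteristic zero.

\subsection{Layout of the paper}
In \S\ref{GS} we construct two dual collections of complexes on $G\times_BB$. In \S\ref{vansec} we filter the diagonal by their products and deduce Theorem \ref{van}. Section \ref{mainsec} contains the dimension estimates and proves the positive results. The exceptions are treated in \S\ref{exc}.

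\section{Analysis of the Grothendieck--Springer resolution}\label{GS}

\subsection{Line bundles}
In this section $G$ is semisimple and simply connected, and all functors are derived. Let $Y=G\times_BB$ be the variety of pairs $(u,B')$, where $B'$ is a Borel subgroup containing $u$. It is projective over $G$ and smooth over $T$. Put $S=k[T]$ and $\D=D^b\mathrm{Coh}^G(Y)$. We write $\Hom^\bullet$ for equivariant Ext groups, which are $S$-modules, and $R\Gamma$ for ordinary, non-equivariant, cohomology. ``Generated'' means generated as a thick subcategory.

\begin{lem}\label{line}
{\rm(i)} $\Hom^\bullet(\oo(\xi),\oo(\eta))$ vanishes unless $\eta\le\xi$. It equals $S$ if $\eta=\xi$.

{\rm(ii)} $H^i(Y,\oo(\lambda))=0$ for $i>0$ and $\lambda$ dominant.
\end{lem}

\begin{proof}
The groups in (i) are $H^\bullet(B,k[B]\otimes k_{\eta-\xi})$, with $B$ acting on itself by conjugation. They are computed by the $T$-invariants of the Hochschild complex $k[U]^{\otimes\bullet}\otimes k[B]\otimes k_{\eta-\xi}$. The weights of $k[U]$ are sums of positive roots, and its zero weight space is $k$. This gives (i).

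For (ii) we use the dual Demazure modules $P(\eta)$ and the minimal relative Schubert modules $Q(\eta)$. The following facts hold in every characteristic. The first two are due to van der Kallen \cite{vdK1} and the third to Mathieu \cite{Ma}; see also \cite{vdK2}.
\begin{itemize}
\item The $B\times B$-module $k[B]$ has an exhaustive filtration with layers $P(-\eta)\otimes Q(\eta)$.
\item One has $H^{>0}(B,P(\xi)\otimes Q(\eta))=0$ for all $\xi,\eta$.
\item The class of $B$-modules filtered by the $P(\xi)$ is stable under tensoring with $k_\lambda$, for $\lambda$ dominant, and with $G$-modules having a good filtration.
\end{itemize}
Now $H^i(Y,\oo(\lambda))=H^i(B,k[G]\otimes k[B]\otimes k_\lambda)$, and the regular representation $k[G]$ has a good filtration. Part (ii) follows.
\end{proof}

\subsection{Reflection functors}
An equivariant complex $\mathcal N$ on $Y\times Y$, supported on $Y\times_GY$, is the kernel of the functor $p_{1*}(\mathcal N\otimes p_2^*(-))$. Let $\theta_\eta$ be the functor of tensoring with $\oo(\eta)$.

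Let $s$ be a simple reflection, with simple root $\alpha$, fundamental weight $\omega$ and minimal parabolic $P_s$. Let $q:Y\to Y_s=G\times_{P_s}P_s$ be the natural map. Consider the $\mathbb P^1$-bundle over $Y$ formed by the triples $(u,B_1,B_2)$ such that $u\in B_1$ and $B_1,B_2$ have the same image in $G/P_s$. In it, $Y\times_{Y_s}Y$ is a divisor of class $\oo(0,\alpha)$. This divisor is the sum of two distinct integral divisors: the diagonal, of class $\oo(\alpha-\omega,\omega)$, and a divisor $Z_s$, of class $\oo(\omega-\alpha,\alpha-\omega)$. Indeed, the fixed points on $\mathbb P^1$ of a triangular matrix with diagonal entries $a,b$ and remaining entry $c$ are given by an equation $z_1((a-b)z_0+cz_1)=0$.

The variety $Z_s$ is stable under the flip of $Y\times Y$. Over regular semisimple elements it is the graph of the deck transformation $s$. It has degree one on the fibers of the $\mathbb P^1$-bundle, so $p_{1*}\oo_{Z_s}=\oo_Y$. By symmetry $p_{2*}\oo_{Z_s}=\oo_Y$.

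Let $\T_s$ be the functor with kernel $\oo_{Z_s}$. It is $S$-linear up to the automorphism $s$, and
\begin{equation}\label{fix}
\T_s\oo\cong\oo,\qquad R\Gamma\circ\T_s\cong R\Gamma,\qquad \T_s\theta_\eta\cong\theta_\eta\T_s\quad\text{if }s\eta=\eta.
\end{equation}
The fiber product $Y\times_{Y_s}Y$ has the expected dimension, so its structure sheaf is the kernel of $\Xi_s=q^*q_*$.

\begin{lem}\label{refl}
{\rm(i)} The kernel of $\T_s$ is invertible, and $\T_s^{-1}\cong\theta_{\omega-\alpha}\T_s\theta_{-\omega}$. For $\F\in\D$ there are distinguished triangles
\begin{equation}\label{tri}
\F\to\Xi_s\F\to\T_s\F,\qquad \T_s^{-1}\F\to\Xi_s\F\to\F.
\end{equation}

{\rm(ii)} Both $\T_s^{\pm1}\oo(\eta)$ lie in the category generated by the $\oo(\xi)$, with $\xi$ on the $\alpha$-string from $\eta$ to $s\eta$. If $s\eta\ge\eta$, then $\T_s\oo(\eta)\cong\oo(s\eta)$ modulo the category generated by the $\oo(\xi)$ with $\xi$ in the interior of this string.
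\end{lem}

\begin{proof}
Put $\T'_s=\theta_{\omega-\alpha}\T_s\theta_{-\omega}$. Restricting functions from $Y\times_{Y_s}Y$ to its two components gives \eqref{tri} at the level of kernels, with $\T_s'$ in place of $\T_s^{-1}$. Hence the kernel of $\T'_s\T_s$ is the fiber of the counit
\[
(q\times1)^*(q\times1)_*\oo_{Z_s}\to\oo_{Z_s}.
\]
As $p_{2*}\oo_{Z_s}=\oo_Y$, the direct image here is the structure sheaf of the graph of $q$. So the counit is the restriction map $\oo_{Y\times_{Y_s}Y}\to\oo_{Z_s}$, whose fiber is the structure sheaf of the diagonal. Thus $\T_s$ has a left inverse and $\T'_s$ has a right inverse. They differ by line bundles, so both are invertible.

Let $I(\eta)$ be the complex of vector bundles on $Y$ attached to $R\mathrm{Ind}_B^{P_s}k_\eta$. The equation of $Z_s$ gives a triangle
\[
\oo(\alpha-\omega)\otimes I(\eta+\omega-\alpha)\to I(\eta)\to\T_s\oo(\eta).
\]
All weights of the first two terms lie on the string. If $s\eta>\eta$, both terms are in degree $1$. The first has weights $\eta+\alpha,\dots,s\eta$, and the second has only the interior weights. If $s\eta=\eta$, use \eqref{fix}. This proves (ii) for $\T_s$. The same computation for $\eta-\omega$, followed by the twist $\theta_{\omega-\alpha}$, gives the assertion for $\T_s^{-1}$.
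\end{proof}

\subsection{Braid relations}
Choose a total order $\prec$ on the dominant weights, of order type $\mathbb N$, refining the dominance order. For dominant $\lambda$, let $\D_{\prec\lambda}$ be generated by the $\oo(\xi)$ with $\xi^+\prec\lambda$. By Lemma \ref{refl}(ii), the functors $\T_s^{\pm1}$ preserve this category, hence also its left and right orthogonals. By Lemma \ref{line}(i), the right orthogonal contains $\oo(\lambda)$ and the left orthogonal contains $\oo(w_0\lambda)$.

\begin{lem}\label{nabla}
For $\eta\in W\lambda$ there is an object $\nabla_\eta$, unique up to isomorphism, that is right orthogonal to $\D_{\prec\lambda}$ and isomorphic to $\oo(\eta)$ in $\D/\D_{\prec\lambda}$. One has $\nabla_\lambda=\oo(\lambda)$, and $\T_s\nabla_\eta\cong\nabla_{s\eta}$ whenever $s\eta\ge\eta$.
\end{lem}

\begin{proof}
The right orthogonal embeds fully faithfully in the quotient, which gives uniqueness. For existence, descend from $\lambda$ to $\eta$ by simple reflections, applying $\T_s^{-1}$ at each step, and use Lemma \ref{refl}(ii). The last formula follows from uniqueness.
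\end{proof}

\begin{prop}\label{braid}
For a reduced expression $w=s_1\cdots s_m$, the kernel of $\T_w=\T_{s_1}\cdots\T_{s_m}$ depends only on $w$, up to isomorphism.
\end{prop}

\begin{proof}
Let $\T,\T'$ come from two reduced expressions of $w$, and let $\mathcal N$ be the kernel of $\T'\T^{-1}$. By Lemma \ref{nabla}, both inverse functors take $\oo(n\rho)$ to $\nabla_{nw^{-1}\rho}$, for $n\ge1$. Hence
\[
p_{1*}(\mathcal N\otimes p_2^*\oo(n\rho))\cong\oo(n\rho),\qquad n\ge1.
\]
The support of $\mathcal N$ is proper over the first factor, and $p_2^*\oo(\rho)$ is relatively ample on it. Taking $n$ large, Serre's theorems show that $\mathcal N$ is a sheaf, flat over the first factor, with Hilbert polynomial $1$. So $\mathcal N$ is a line bundle on the graph of a morphism $Y\to Y$. This morphism is the identity, because it is so over regular semisimple elements. The displayed isomorphism shows that the line bundle is equivariantly trivial.
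\end{proof}

\subsection{The dual collection}
For $\eta\in W\lambda$, let $x_\eta$ and $y_\eta$ be the shortest elements of $W$ with $x_\eta\eta=w_0\lambda$ and $y_\eta\eta=\lambda$. Then $\nabla_\eta=\T_{y_\eta}^{-1}\oo(\lambda)$. We define
\[
\Delta_\eta=\T_{x_\eta}^{-1}\oo(w_0\lambda),\qquad\text{so that}\quad \T_s\Delta_\eta\cong\Delta_{s\eta}\ \text{ if }s\eta<\eta.
\]
List the weights as $\eta_1,\eta_2,\dots$, ordering the orbits by $\prec$ and each orbit by increasing $\ell(x_\eta)$. Write $\Delta_n,\nabla_n$ for the objects attached to $\eta_n$, and let $\D_n$ be generated by $\oo(\eta_1),\dots,\oo(\eta_n)$.

\begin{prop}\label{dual}
{\rm(i)} $\Hom^\bullet(\Delta_i,\nabla_j)$ vanishes for $i\ne j$. For $i=j$ it is a free $S$-module of rank one in degree zero.

{\rm(ii)} There is a morphism $\Delta_n\to\nabla_n$ with cone in $\D_{n-1}$. Each of the families $(\Delta_i)_{i\le n}$ and $(\nabla_i)_{i\le n}$ generates $\D_n$.
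\end{prop}

\begin{proof}
We compute $\Hom^\bullet(\Delta_\xi,\nabla_\eta)$. It vanishes if $\xi^+\ne\eta^+$, since $\Delta_\xi$ is left orthogonal to $\D_{\prec\xi^+}$ and $\nabla_\eta$ is right orthogonal to $\D_{\prec\eta^+}$. For $\xi,\eta\in W\lambda$ we use induction on $\ell(x_\xi)$. If $\xi=w_0\lambda$, left orthogonality lets us replace $\nabla_\eta$ by $\oo(\eta)$, and Lemma \ref{line}(i) applies. Otherwise choose $s$ with $s\xi<\xi$. It suffices to show that
\[
\Hom^\bullet(\Delta_{s\xi},\T_s\nabla_\eta)\cong\Hom^\bullet(\Delta_{s\xi},\nabla_{s\eta}).
\]
This is clear if $s\eta\ge\eta$. If $s\eta<\eta$, then \eqref{tri} gives morphisms $\nabla_{s\eta}\to\Xi_s\nabla_\eta\to\T_s\nabla_\eta$ whose cones are shifts of $\nabla_\eta$. In this case $\eta\ne s\xi$, so $\Hom^\bullet(\Delta_{s\xi},\nabla_\eta)=0$ by induction. This proves (i).

The $\nabla_i$, $i\le n$, generate $\D_n$ by construction. Let $\mathcal E_m$ be generated by $\D_{\prec\lambda}$ and the $\nabla_\xi$ with $\xi\in W\lambda$, $\ell(x_\xi)<m$. By \eqref{tri} and Lemma \ref{nabla}, both $\T_s^{\pm1}\nabla_\xi$ are isomorphic to $\nabla_{s\xi}$ modulo $\nabla_\xi$. In particular $\T_s^{\pm1}\mathcal E_m\subset\mathcal E_{m+1}$. Induction on $m=\ell(x_\eta)$ now gives $\Delta_\eta\cong\nabla_\eta$ modulo $\mathcal E_m$. Thus $\Delta_n\cong\nabla_n$ modulo $\D_{n-1}$. This isomorphism lifts to a morphism in $\D$, since $\Delta_n$ is left orthogonal to $\D_{n-1}$ by (i). Part (ii) follows.
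\end{proof}

\subsection{Positivity}
Write $\F^\vee$ for the derived dual of $\F$. The next result concerns non-equivariant cohomology.

\begin{prop}\label{pos}
For any $\eta$ and any dominant $\mu$, the complex $R\Gamma(\nabla_\eta\otimes\Delta_\eta^\vee\otimes\oo(\mu))$ has no cohomology in positive degrees.
\end{prop}

\begin{proof}
Let $\widehat W=W\ltimes\XX$, with translations $t_\eta$ and length function
\[
\ell(wt_\eta)=\sum_{\alpha>0,\ w\alpha>0}|\langle\eta,\alpha^\vee\rangle|+\sum_{\alpha>0,\ w\alpha<0}|1+\langle\eta,\alpha^\vee\rangle|.
\]
By \eqref{fix}, Lemma \ref{refl}(i) and Proposition \ref{braid}, the functors $\T_s,\theta_\eta$ satisfy the relations of the Bernstein presentation of the braid group of $\widehat W$, see \cite[\S1.1]{BR}, \cite[\S2.2]{MR}. These relations are preserved by reversing words, so we may let the braid group act on the right. We obtain functors $J_w$, $w\in\widehat W$, with
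\[
J_s=\T_s,\qquad J_{t_\lambda}=\theta_\lambda\ \ (\lambda\text{ dominant}),\qquad J_{ww'}\cong J_{w'}J_w\ \text{ if }\ell(ww')=\ell(w)+\ell(w').
\]
In the braid group, the generator attached to any simple reflection of $\widehat W$ is conjugate to one attached to a simple reflection of $W$ \cite[Lemma 2.1.1]{BM}. Hence triangles of the form \eqref{tri} exist for all the $J_s$.

Let $\mathcal P$ be the smallest class of objects that contains all $J_w\oo$ and is closed under extensions and the shift $[1]$. We claim that every $J_v$ preserves $\mathcal P$. This is clear if $\ell(v)=0$. Let $s\in\widehat W$ be simple and $\F=J_w\oo$. If $\ell(ws)>\ell(w)$, then $J_s\F=J_{ws}\oo$. Otherwise $J_s^{-1}\F=J_{ws}\oo$. The second triangle of \eqref{tri} then gives $\Xi_s\F\in\mathcal P$, and the first gives $J_s\F\in\mathcal P$. The claim follows.

By \eqref{fix}, the complex $R\Gamma(J_w\oo)$ depends only on the double coset $WwW$, which contains a dominant translation. So Lemma \ref{line}(ii) shows that objects of $\mathcal P$ have no cohomology in positive degrees.

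Finally put $\lambda=\eta^+$, $x=x_\eta$, $y=y_\eta$. For $\alpha>0$, one has $y\alpha<0$ exactly when $\langle\eta,\alpha^\vee\rangle<0$. Hence $t_\lambda y=yt_\eta$ has length $\ell(t_\lambda)-\ell(y)$. It follows that $\theta_\lambda\cong\T_yJ_{t_\lambda y}$, so $\nabla_\eta=J_{t_\lambda y}\oo\in\mathcal P$. The kernel of $\T_x$ is invertible, so $\T_x$ is also an equivalence of the non-equivariant category. Therefore
\[
R\Gamma(\nabla_\eta\otimes\Delta_\eta^\vee\otimes\oo(\mu))\cong R\Gamma(\theta_{-w_0\lambda}\T_x\theta_\mu\nabla_\eta),
\]
and the object on the right belongs to $\mathcal P$.
\end{proof}

\section{The vanishing theorem}\label{vansec}

\subsection{A filtration of the diagonal}
We keep the assumptions of \S\ref{GS}. The smooth variety $Y\times_TY$ carries an action of $G\times G$. Equivariant quasi-coherent sheaves on it are the same as $B\times B$-equivariant modules over $k[B\times_TB]$. Let $\K$ be the direct image of the structure sheaf under the affine morphism
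\[
G\times Y\to Y\times_TY,\qquad(g,y)\mapsto(y,gy).
\]
On quotient stacks this morphism is the diagonal of $Y/G$ over $T$. Writing $\boxtimes$ for the external product over $T$, adjunction gives $\Hom^\bullet(\F\boxtimes\mathcal G^\vee,\K)=\Hom^\bullet(\F,\mathcal G)$ for $\F,\mathcal G\in\D$.

\begin{prop}\label{diag}
There are complexes $\K=\K_0,\K_1,\K_2,\dots$ and distinguished triangles
\[
\nabla_n\boxtimes\Delta_n^\vee\to\K_{n-1}\to\K_n
\]
such that the homotopy colimit of the $\K_n$ is zero.
\end{prop}

\begin{proof}
Put $E_{ij}=\Delta_i\boxtimes\nabla_j^\vee$ and $F_n=\nabla_n\boxtimes\Delta_n^\vee$. By Proposition \ref{dual}(i) and the K\"unneth formula over $S$, the module $\Hom^\bullet(E_{ij},F_n)$ is $S$ for $i=j=n$ and zero otherwise. We construct $\K_n$ so that
\begin{equation}\label{ind}
\Hom^\bullet(E_{ij},\K_n)\cong S\ \text{ if }i=j>n,\qquad \Hom^\bullet(E_{ij},\K_n)=0\ \text{ otherwise}.
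\end{equation}
For $n=0$ this is Proposition \ref{dual}(i).

Proposition \ref{dual}(ii) gives a morphism $E_{nn}\to F_n$ whose cone lies in the category generated by the $E_{ij}$ with $i,j\le n$, $(i,j)\ne(n,n)$. These objects are left orthogonal to $\K_{n-1}$. So a generator of $\Hom(E_{nn},\K_{n-1})$ factors through a morphism $F_n\to\K_{n-1}$. On $\Hom(E_{nn},-)$ this morphism induces a surjection $S\to S$, hence an isomorphism. Its cone $\K_n$ satisfies \eqref{ind}.

Each $\Delta_n,\nabla_n$ is obtained from a line bundle by at most $N$ functors $\T_s^{-1}$. So the $F_n$, and therefore the $\K_n$, are uniformly bounded. Rational group cohomology commutes with direct sums, so $\Hom^\bullet(E_{ij},-)$ commutes with the homotopy colimit $\K_\infty$ of this sequence. By \eqref{ind}, the bounded complex $\K_\infty$ is right orthogonal to all $E_{ij}$, hence to all $\oo(\xi)\boxtimes\oo(\eta)$. If it were nonzero, its lowest cohomology module would contain a $B\times B$-eigenvector. This would give a nonzero morphism from a shift of one of these line bundles.
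\end{proof}

\subsection{Proof of Theorem \ref{van} for groups}
For a central isogeny $G'\to G$ one has $B'=B\times_TT'$. The cohomology for $G'$ is thus obtained from that for $G$ by the faithfully flat base change $T'^2\to T^2$. A torus factor plays no role. So we may assume that $G$ is semisimple and simply connected.

Let $\Psi$ be the functor that restricts a complex to the diagonal $Y\subset Y\times_TY$, tensors it with $\oo(\mu)$, and applies $R\Gamma$. It commutes with homotopy colimits.

The sheaf $\K$ corresponds to the morphism $B\times B\to B\times_TB$, $(u,g)\mapsto(u,gug^{-1})$. The diagonal of $B\times_TB$ is the fiber over $1$ of the flat morphism $(u,u')\mapsto uu'^{-1}\in U$. The composite of these two morphisms is the commutator. Hence the derived restriction of $\K$ to $Y$ is the direct image of $\A$ under the affine morphism $\tG\to Y$, and $\Psi(\K)=R\Gamma(\tG,\A\otimes\oo(\mu))$.

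By Propositions \ref{pos} and \ref{diag}, the maps $H^i\Psi(\K_{n-1})\to H^i\Psi(\K_n)$ are bijective for $i>0$. Their direct limit is zero, so $H^i\Psi(\K)=0$. \qed

\subsection{Proof of Theorem \ref{van} for Lie algebras}
One has $\fb=\fb_{\rm ad}\times_{\ft_{\rm ad}}\ft$. So the complex $R\Gamma(\tG,\A\otimes\oo(\mu))$ is obtained from the one for the adjoint group, with the same line bundle on $G/B$, by derived base change along $\ft^2\to\ft_{\rm ad}^2$. Vanishing in positive degrees is preserved by this operation, and it descends if $\ft\to\ft_{\rm ad}$ is onto. By the K\"unneth formula, it therefore suffices to treat $GL_n$, $Sp_{2n}$, $SO_n$ and the adjoint exceptional groups.

As $p$ is zero or good, the trace form of the natural, resp.\ adjoint, representation of such a group is nondegenerate on $\g$. Following \cite{BaR}, let $\phi(g)$ be the orthogonal projection of $g-1$ to $\g$. The map $\phi:G\to\g$ is equivariant, $\phi(1)=0$, and $d\phi_1$ is the identity. Equivariance under a regular cocharacter shows that $\phi$ maps $B$ to $\fb$ and $T$ to $\ft$, compatibly with the projections $B\to T$ and $\fb\to\ft$.

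Thus, near $(1,1)$, the diagonal of $B\times_TB$ is the zero scheme of the regular section $\phi(u)-\phi(u')\in\fn$. It follows that, on a $B$-stable neighborhood of $(1,1)\in B\times B$, the complex $\A$ of the group is the Koszul complex of $x-\Ad_gx$, where $x=\phi(u)$. Differentiating the equivariance of $\phi$ gives
\[
d\phi_g(x-\Ad_gx)=[x,\phi(g)],
\]
where tangent spaces are identified by right translation. For $g\in B$ near $1$, the map $d\phi_g$ restricts to an automorphism of $\fn$. Hence $\phi\times\phi$ identifies the formal neighborhoods of $G/B$ in the two versions of $\tG$, together with the two complexes $\A$.

The subvariety $G/B$ is the set-theoretic fiber of $\pi$ over the unit, resp.\ the origin. By the theorem on formal functions, $R^i\pi_*(\A\otimes\oo(\mu))$ vanishes near the origin of $\g^2\times\ft^2$ for $i>0$. This sheaf is equivariant under dilations, so it is zero. \qed

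\section{Proof of the main theorems}\label{mainsec}

\subsection{An open subset}
In this section we treat simultaneously an arbitrary group and a Lie algebra satisfying the hypotheses of Theorem \ref{mainL}(ii). We use the notation of the group case for both. Call an element \emph{regular} if it lies in only finitely many Borel subgroups, resp.\ subalgebras. Let $\UU\subset G^2\times T^2$ be the open set of those $(u_1,u_2,t_1,t_2)$ that satisfy one of the following conditions:
\begin{itemize}
\item no root kills $t_2$;
\item at most one positive root kills $t_1$, and $u_1$ is regular.
\end{itemize}
Put $\tX^\circ=\tX\cap\pi^{-1}(\UU)$. At each of its points $u_1$ or $u_2$ is regular, so $\pi:\tX^\circ\to\UU$ is finite.

\begin{lem}\label{dim}
{\rm(i)} The locus in $\pi(\tX)$ where some root kills $t_1$ has dimension at most $d-1$.

{\rm(ii)} The set $\pi(\tX)\smallsetminus\UU$ has dimension at most $d-2$.
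\end{lem}

The proof is given in \S\S\ref{dimG}--\ref{dimL}. We first record a consequence.

\begin{lem}\label{open}
The scheme $\tX^\circ$ is an integral local complete intersection, birational to $X$, and $\A\cong\oo_{\tX^\circ}$ over $\UU$. If $d\alpha\ne0$ for all roots $\alpha$, then $\tX^\circ$ is smooth.
\end{lem}

\begin{proof}
Locally $\tX$ is cut out by $N$ equations in a smooth variety of dimension $d+N$. The open part where no root kills $t_1$ is $G/T\times T^{\rm reg}\times T$, which is smooth and irreducible of dimension $d$. By Lemma \ref{dim}(i), its complement in $\tX^\circ$ has smaller dimension. So the equations form a regular sequence along $\tX^\circ$, and $\tX^\circ$ is integral.

On this open part $\pi$ is unramified. It is injective where $t_1$ has trivial stabilizer in $W$. Such $t_1$ exist; for Lie algebras this uses $p\ne2$, which makes $W$ act faithfully on $\ft$. Birationality follows.

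At a commuting pair in $B\times B$, the differential of the commutator has image $(\Ad u_1-1)\fb+(\Ad u_2-1)\fb$. This is all of $\fn$ if one of the $t_i$ is killed by no root. At the remaining points of $\tX^\circ$ we may conjugate $u_1$ to $t_1v$, where $1\ne v\in U_{-\alpha}$ and $\alpha$ is the only positive root killing $t_1$. Then $(\Ad u_1-1)\fb$ contains the root spaces of $\fn$ other than $\g_{-\alpha}$. It also contains $(\Ad u_1-1)\ft=d\alpha(\ft)\,\g_{-\alpha}$. So the differential is onto if $d\alpha\neq0$. The Lie algebra case is the same, with $\operatorname{ad}u_i$ in place of $\Ad u_i-1$.
\end{proof}

\subsection{Proof of Lemma \ref{dim} for groups}\label{dimG}
Fix $t_1$. The semisimple part of $u_1$ is conjugate to $t_1$, so $u_1$ ranges over finitely many conjugacy classes \cite{Lu}. Commuting pairs with $u_1$ in a given class form a variety of dimension $\dim G$, and $u_2$ determines $t_2$ up to finitely many choices. So the fibers of the projection $\pi(\tX)\to T$ given by $t_1$ have dimension at most $\dim G$. This proves (i). It also disposes of the points where two positive roots kill $t_1$.

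At any other point of $\pi(\tX)\smallsetminus\UU$, exactly one positive root kills $t_1$, the element $u_1$ is not regular, and $u_2$ is not regular semisimple. After conjugation, $u_1=t_1$ and $u_2\in Z_B(t_1)\subset L=Z_G(t_1)^0$. Thus $u_2$ lies in a proper closed conjugation-invariant subset of $L$. These points form a set of dimension at most $(r-1)+\dim G/L+(\dim L-1)=d-2$. \qed

\subsection{Proof of Lemma \ref{dim} for Lie algebras}\label{dimL}
Stratify $\pi(\tX)$ by the set $R'$ of roots that kill both $t_1$ and $t_2$. Since $p$ is zero or good, $R'$ is the root system of a Levi subgroup $L$. Let $m$ be its rank, and let $m-\delta$ be the dimension of the span of the $d\alpha$, $\alpha\in R'$.

A point of the stratum is conjugate to $(t_1+n_1,t_2+n_2,t_1,t_2)$, where $n_1,n_2\in\fn\cap\operatorname{Lie}L$ commute. Premet \cite{Pre} proved that, for a simply connected semisimple group in good characteristic, the commuting pairs of nilpotent elements form a variety of the same dimension as the group. Applying this to the simply connected cover of $[L,L]$, we see that the stratum has dimension at most
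\begin{equation}\label{stratum}
\dim G/L+\dim[L,L]+2(r-m+\delta)=d-(m-2\delta).
\end{equation}

If $m=0$, the stratum is the image of an open subset of $G/T\times\ft^2$. Its points outside $\UU$ have both $t_1$ and $t_2$ on root hyperplanes, so both assertions are clear. If $m=1$, then $\delta=0$ and the stratum is irreducible of dimension at most $d-1$. Its general point lies in $\UU$, since there $n_1\ne0$ and only one positive root kills $t_1$.

It remains to show that $m-2\delta\ge2$ when $m\ge2$. We may assume $\delta>0$. The linear relations among the differentials of the simple roots of $R'$ lie in the kernel of its Cartan matrix modulo $p$. As $p$ is odd and good, this kernel has dimension $f$, the number of components of type $A_{jp-1}$. Thus $\delta\le f$ and $m\ge(p-1)f$.

Suppose that $m-2\delta\le1$. Then $p=3$, $\delta=f$, and all these components have type $A_2$. The simple roots $\alpha,\beta$ of such a component satisfy $\alpha-\beta\in3\XX$. We may assume that they are simple roots of $G$. Any other simple root $\gamma$ is adjacent to at most one of them, and $\langle\alpha-\beta,\gamma^\vee\rangle\in\{0,\pm1,\pm2\}$. This number is divisible by $3$, so $\gamma$ is adjacent to neither. Hence $\alpha,\beta$ span a component of the root system of $G$. Its weight lattice is spanned by $\alpha$, $\beta$ and $(\alpha-\beta)/3$, so it lies in $\XX$. Thus $SL_3$ is a direct factor of $G$, which was excluded. \qed

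\subsection{Proof of Theorems \ref{mainG}(ii) and \ref{mainL}(ii)}\label{complete}
The determinant of the normal bundle of $G/B$ in $G\times_BU$ is $\oo(-2\rho)$, so $\A^\vee\cong\A\otimes\oo(-2\rho)[-N]$. The variety $\tG$ has dimension $d+N$ and canonical bundle $\oo(2\rho)$. Write $\mathbb D$ for Grothendieck duality and put $\R=R\pi_*\A$. Since $\pi$ is proper, we get
\begin{equation}\label{self}
\mathbb D\R\cong\R[d].
\end{equation}

By Theorem \ref{van}, the complex $\R$ lies in degrees $\le0$. By Lemmas \ref{dim} and \ref{open}, its support has dimension $d$. Hence $\mathbb D\R$ lies in degrees $\ge-d$. Now \eqref{self} shows that $\R$ is a sheaf whose dual is concentrated in degree $-d$. That is, $\R$ is Cohen--Macaulay of pure dimension $d$.

By Lemma \ref{dim}(ii), this sheaf has depth at least two along the complement of $\UU$. Therefore
\[
\Gamma(\R)=\Gamma(\UU,\R)=\Gamma(\tX^\circ,\oo).
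\]
This ring is thus a Cohen--Macaulay domain, finite and birational over $k[X]$. By \eqref{self} it is isomorphic to its canonical module as a $k[X]$-module. The isomorphism is linear over $\Gamma(\R)$, since both modules are torsion-free and the extension is birational. So $\Spec\Gamma(\R)$ is Gorenstein with trivial canonical sheaf. In the group case this conclusion holds with no exceptions.

If $d\alpha\ne0$ for all roots, then $\tX^\circ$ is smooth. So $\Gamma(\R)$ is normal, and $\Spec\Gamma(\R)=X_\norm$. This proves both statements, except for the assertion on base change, which is proved next. \qed

\subsection{Proof of Theorem \ref{mainZ}}\label{overZ}
The objects $\tG,\A,\UU,\R$ and the isomorphism \eqref{self} are defined over $\Z$, and $\R_\Z\otimes^L_\Z k=\R_k$. By \S\ref{complete}, the right side is a Cohen--Macaulay sheaf for every $k$. Hence $\R_\Z$ is a $\Z$-flat sheaf, see \cite[Lemma 1.4.1]{BR}. It has depth at least two along the complement of $\UU$, because its fibers do.

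By Lemma \ref{open}, the equations of $\tX^\circ_\Z$ form a regular sequence on each fiber. So $\tX_\Z^\circ$ is a flat local complete intersection over $\Z$, and $\Gamma(\R_\Z)=\Gamma(\tX^\circ_\Z,\oo)$. The generic fiber of $\tX^\circ_\Z$ is smooth and irreducible, and the special fibers are generically smooth. By Serre's criterion, $\tX^\circ_\Z$ is normal and integral.

Thus $\Gamma(\R_\Z)$ is a normal domain, finite and birational over $\Z[X]$, and its spectrum is $X_\norm$. Its geometric fibers are the integral Gorenstein schemes $\Spec\Gamma(\R_k)$ of \S\ref{complete}. The relative dualizing sheaf is trivial by \eqref{self}. \qed

\section{The exceptional cases}\label{exc}

\subsection{Two lemmas}
Both exceptions come from singularities of the following kind.

\begin{lem}\label{segre}
Let $A$ be a finitely generated positively graded normal domain of dimension at least two, with $A_0=k$ and canonical module $A(-c)$, where $c>2$. Then the Segre product $A^\#=\bigoplus_nA_n\otimes k[z_1,z_2]_n$ is normal, and it is not Gorenstein at its vertex.
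\end{lem}

\begin{proof}
The ring $A^\#$ consists of the $\mathbb G_m$-invariants in $A[z_1,z_2]$, so it is normal. The quotient map is a $\mathbb G_m$-torsor outside subsets of codimension at least two. Hence the canonical module of $A^\#$ is $\bigoplus_nA_{n-c}\otimes k[z_1,z_2]_{n-2}$, cf.\ \cite{GW}. Its lowest nonzero component has dimension $c-1>1$, so it is not cyclic at the vertex.
\end{proof}

\begin{lem}\label{levi}
Let $L\supset T$ be a connected reductive subgroup of $G$. Let $X(L)'\subset X(L)$ be the open set where no root outside $L$ kills $t_1$. If $X(G)_\norm$ is Gorenstein, then so is $X(L)'_\norm$. The same holds for Lie algebras when $p\ne2$.
\end{lem}

\begin{proof}
The natural morphism $G\times_LX(L)'\to X(G)$ is birational, as both sides are birational to $G/T\times T^2$. It is quasi-finite, because the semisimple part of $u_1$ is $L$-conjugate to $t_1$ on $X(L)$, and $Z_G(t_1)^0\subset L$. By Zariski's main theorem it induces an open embedding of normalizations.
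\end{proof}

\subsection{Proof of Theorem \ref{mainG}(i)}\label{sp}
Let $p=2$, and first let $G=SL_2$. Take a $2\times2$ matrix $P$ of variables of degree $2$ and a variable $w$ of degree $1$. Put
\[
A=k[P,w]/(\det P,\ \operatorname{tr}P-w^2).
\]
This is the hypersurface $P_{11}^2+w^2P_{11}+P_{12}P_{21}=0$. It has dimension three and an isolated singularity, so it is normal. Its canonical module is $A(4-7)=A(-3)$.

The ring $A^\#$ is generated by the $z_iw$ and the entries of the $z_iz_jP$. It is finite and birational over the subring generated by the $z_iw$ and the entries of the $z_i^2P$. On the open set where $a_i=1+z_iw$ is invertible for $i=1,2$, put
\[
u_i=a_i+a_i^{-1}z_i^2P,\qquad t_i=\operatorname{diag}(a_i,a_i^{-1}).
\]
Then $\det u_i=a_i^2+z_i^2w^2=1$. If $w\ne0$, the matrix $P$ is diagonalizable of rank one, and $(u_1,u_2)$ is conjugate to $(t_1,t_2)$. We obtain a morphism from this open set to $X(SL_2)$. One recovers $z_iw$ and $z_i^2P$ from $(u_i,t_i)$, and both varieties have dimension four. So the morphism is finite and birational, that is, it is the normalization. By Lemma \ref{segre}, the variety $X(SL_2)_\norm$ is not Gorenstein over $(1,1,1,1)$.

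In general there is a root $\alpha=2\chi$ with $\chi\in\XX$. As $\langle\chi,\alpha^\vee\rangle=1$, the Levi subgroup with roots $\pm\alpha$ is $L=SL_2\times\ker\chi$. Hence $X(L)=X(SL_2)\times(\ker\chi)^2$. A general element of the torus $\ker\chi$ is killed only by $\pm\alpha$. So $X(L)'_\norm$ is not Gorenstein, and Lemma \ref{levi} applies. \qed

\subsection{Proof of Theorem \ref{mainL}(i)}\label{sl3}
Let $p=3$. The formation of $\xx_\norm$ commutes with products, so it suffices to treat $SL_3$ and $G_2$.

For $\mathfrak{sl}_3$, the space $\ft$ is spanned by the identity matrix and $h=\operatorname{diag}(1,0,-1)$. Let $\Spec A$ be the scheme of pairs $(P,w)\in\mathfrak{sl}_3\times\mathbb A^1$ such that $P$ has characteristic polynomial $\lambda^3-w^2\lambda$. It is a complete intersection of a quadric and a cubic in $\mathbb A^9$, so its canonical module is $A(-4)$. It is smooth where $P$ has a cyclic vector, since the characteristic polynomial map on $\mathfrak{gl}_3$ is smooth there. The remaining locus has codimension three, so $A$ is a normal domain. The formula
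\[
(c_1+z_1P,\ \ c_2+z_2P,\ \ c_1+z_1wh,\ \ c_2+z_2wh),\qquad (c_1,c_2)\in\mathbb A^2,
\]
identifies $\mathbb A^2\times\Spec A^\#$ with $\xx(\mathfrak{sl}_3)$. By Lemma \ref{segre}, this variety is normal and is not Gorenstein at any of the points $(c_1,c_2,c_1,c_2)$.

For $G_2$, let $L\cong SL_3$ be the subgroup generated by the long root subgroups. No short root kills a nonzero scalar matrix $c_1\in\mathfrak{sl}_3$. Lemma \ref{levi} completes the proof. \qed

\end{document}
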